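\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\def\R{\mathbb R}
\def\RP{\mathbb{RP}}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\vol{\mathrm{vol}}
\def\Ric{\mathrm{Ric}}
\def\K{\mathcal K}

\begin{document}
\title[Volume spectrum and Laplace spectrum]{A sharp comparison between the volume spectrum and the Laplace spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under a lower bound on Ricci curvature, we show that every width $\omega_p(M)$ controls the Laplace eigenvalue $\lambda_p(M)$ with the same index. For nonnegative Ricci curvature the inequality reads $\pi\,\omega_p(M)\geq \vol(M)\sqrt{\lambda_p(M)}$. It is sharp for every $p$ in every dimension, and equality forces a local splitting.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n+1\geq 3$, and let $0=\lambda_0<\lambda_1\leq\lambda_2\leq\ldots$ be the eigenvalues of its Laplacian. They are the min-max values of the Rayleigh quotient on the projective space of $W^{1,2}(M)$, and Weyl's law gives
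\begin{equation}\label{weyl}
\lim_{p\to\infty}\sqrt{\lambda_p}\,p^{-\frac1{n+1}}=2\pi\big(\vol(B)\vol(M)\big)^{-\frac1{n+1}},
\end{equation}
where $B$ is the unit ball of $\R^{n+1}$.

The space of mod $2$ boundaries of dimension $n$ in $M$ has the same weak homotopy type as that projective space. Gromov \cite{gromov0,gromov} used this to define the volume spectrum $\{\omega_p(M)\}_{p\in\N}$, with area in place of the Rayleigh quotient (see Section \ref{widths}). Its order of growth was found by Gromov and Guth \cite{guth}, and Liokumovich, Marques, and Neves \cite{lmn} proved that
\begin{equation}\label{lmn}
\lim_{p\to\infty}\omega_p(M)\,p^{-\frac1{n+1}}=a(n)\vol(M)^{\frac n{n+1}}
\end{equation}
for a universal constant $a(n)$. This law was extended to mod $2$ cycles of higher codimension in \cite{guth-liokumovich,staffa,wu}. The constant is known only for surfaces, where $a(1)=\sqrt\pi$ by Chodosh and Mantoulidis \cite{chodosh-mantoulidis}.

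The two spectra are usually related by analogy. Formulas \eqref{weyl} and \eqref{lmn} show that $\omega_p(M)$ and $\vol(M)\sqrt{\lambda_p}$ become proportional as $p\to\infty$, but they say nothing about a given $p$. We prove a sharp inequality between the two spectra, term by term.

\subsection{Comparison Theorem}\label{main1}
{\em If $M$ has nonnegative Ricci curvature, then
$$\omega_p(M)\geq\frac1\pi\,\vol(M)\sqrt{\lambda_p(M)}\quad\mbox{for all }p\in\N.$$
If equality holds for some $p$, then $M$ carries a parallel line field, and so its universal cover splits off a line isometrically.}
\medskip

The constant cannot be improved for any $p$ or $n$. In fact, the theorem computes the widths of products with a circle over an explicit range. We denote by $S^1_\ell$ the circle of length $\ell$.

\subsection{Corollary}\label{products}
{\em Let $N^n$ be closed and connected, with nonnegative Ricci curvature. If $j\in\N$ and $2\pi j\leq\ell\sqrt{\lambda_1(N)}$, then
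$$\omega_{2j-1}(N\times S^1_\ell)=\omega_{2j}(N\times S^1_\ell)=2j\,\vol(N),$$
and equality holds in Theorem \ref{main1} for $p=2j-1$ and $p=2j$.}
\medskip

Linear growth of the widths on sufficiently long cylinders goes back to Song \cite{song}. The first widths of $S^2\times S^1$ are studied in \cite{products}.

Letting $p\to\infty$ on a flat torus, we obtain from Theorem \ref{main1}, \eqref{weyl}, and \eqref{lmn} that
\begin{equation}\label{constant}
a(n)\geq 2\,\vol(B)^{-\frac1{n+1}}.
\end{equation}
For instance $a(2)\geq(6/\pi)^{1/3}$, which is one half of the upper bound given by zero sets of polynomials on $S^3$.

\subsection{}\label{model.intro} There is a version for every lower bound on Ricci curvature. Given $\kappa\in\R$, set
$$w(t)=\cos^n(\sqrt\kappa\,t),\qquad w(t)=1,\qquad w(t)=\cosh^n(\sqrt{-\kappa}\,t)$$
for $\kappa>0$, $\kappa=0$, $\kappa<0$ respectively, where $|t|\leq\pi/(2\sqrt\kappa)$ in the first case. Put $\lambda_*=(n+1)\max\{\kappa,0\}$. For every $\mu>\lambda_*$ there is a unique $D=D(\mu)>0$ such that $\mu$ is the least eigenvalue of
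\begin{equation}\label{ode}
-(w\varphi')'=\mu w\varphi,\qquad\varphi(0)=0,\quad\varphi'(D)=0.
\end{equation}
We define
$$m(\mu)=\int_{-D(\mu)}^{D(\mu)}w(t)\,dt.$$
When $\kappa>0$, we extend $m$ continuously to $\lambda_*$ by taking $D(\lambda_*)=\pi/(2\sqrt\kappa)$. When $\kappa=0$, we have $m(\mu)=\pi/\sqrt\mu$. Recall that $\Ric\geq n\kappa$ implies $\lambda_1\geq\lambda_*$, by Lichnerowicz's theorem.

\subsection{Comparison Theorem for a lower Ricci bound}\label{main2}
{\em If $\Ric\geq n\kappa$, then
$$\omega_p(M)\geq\frac{\vol(M)}{m(\lambda_p(M))}\quad\mbox{for all }p\in\N.$$}

On the unit sphere, equality holds for $1\leq p\leq n+2$. When $\Ric\geq n$, the L\'evy--Gromov inequality bounds $\omega_p(M)/\vol(M)$ from below by $\vol(S^n)/\vol(S^{n+1})$, and Theorem \ref{main2} improves that bound whenever $\lambda_p>n+1$. This leads to a sphere theorem for the volume spectrum.

\subsection{Corollary}\label{sphere}
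{\em There is $\varepsilon(n)>0$ such that, if $\Ric\geq n$ and
$$\frac{\omega_{n+1}(M)}{\vol(M)}\leq\frac{\vol(S^n)}{\vol(S^{n+1})}+\varepsilon(n),$$
then $M$ is diffeomorphic to $S^{n+1}$.}
\medskip

For $p=1$ these results belong with Buser's inequality \cite{buser}, which bounds $\lambda_1$ by the Cheeger constant using the distance to a single hypersurface. One-dimensional models appear in its refinement by Agol and Benson \cite{benson}. Ledoux \cite{ledoux} proved Buser's inequality with the heat flow, and De Ponti and Mondino \cite{deponti-mondino} sharpened his argument. Their method, combined with the Borsuk--Ulam theorem, would give the inequality of Theorem \ref{main1} with a smaller constant. The splitting statement and the two corollaries depend on having the sharp bound, for which we use a nonlinear deformation.

\subsection{Overview of proof}\label{overview}
We describe the case $\kappa=0$. The idea is to join the two spectral problems by a family of energies along which all min-max values are monotone. For $\mu>0$ and $|u|\leq1$, consider
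$$e_\mu(u)=\frac1\pi\int_M\frac{|\nabla u|^2}{\sqrt\mu}+\sqrt\mu\,(1-u^2).$$
This is the Allen--Cahn energy with the double obstacle potential \cite{blowey-elliott}.

As $\mu\to\infty$ the energy approximates area, and a theorem of Dey \cite{dey} provides a $p$-parameter family of functions on which $e_\mu$ is at most $\omega_p(M)+\delta$. At the other end, every $p$-parameter family contains a function orthogonal to the first $p$ eigenfunctions. Since the energy is quadratic, this function satisfies
$$e_{\lambda_p}(u)\geq\frac1\pi\vol(M)\sqrt{\lambda_p}.$$
The role of the eigenvalues as thresholds in Allen--Cahn min-max theory was observed by Gaspar and Guaraco \cite{gaspar-guaraco}.

It remains to carry a family from large $\mu$ down to $\lambda_p$ without raising its energy. The derivative of $e_\mu(u)$ in $\mu$ has the sign of
$$\int_M\mu(1-u^2)-|\nabla u|^2.$$
At a critical point the integrand is nonnegative, by a gradient estimate of the kind found by Modica \cite{modica}. We therefore lower $\mu$ in very small steps and apply an odd, energy decreasing map at each step. Near critical points the change of $\mu$ has the right sign. Away from them, its cost is paid by the decrease in energy.

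When $\kappa\neq0$, we use a gradient estimate modeled on those of Kr\"oger \cite{kroger} and Bakry--Qian \cite{bakry-qian} for eigenfunctions. It no longer gives a pointwise sign. We recover the sign of the integral by testing the equation against a suitable function of $u$ (Proposition \ref{integral}).

\subsection{Some questions}
Our results do not determine $a(n)$, which was the first question raised in \cite{lmn}. We do not expect \eqref{constant} to be an equality, because the extremal functions behind Theorem \ref{main1} depend locally on one variable.

A second question is whether the widths in codimension $c>1$ satisfy a sharp lower bound in terms of $\vol(M)\lambda_p^{c/2}$, and which curvature condition this would require.
\medskip

Section \ref{setup} fixes notation and relates the energies to the widths. In Section \ref{stationary} we prove the estimates for critical points, and in Section \ref{monotonicity.section} we construct the deformation. Section \ref{proofs} contains the proofs of the results stated above. Two elementary lemmas are proved in the appendices.

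\section{Definitions and setup}\label{setup}

From now on $\Ric\geq n\kappa$. Integrals over subsets of $M$ are taken with respect to the volume measure, and $\|\cdot\|$ denotes the $L^2$ norm.

\subsection{Widths}\label{widths}
Let $\mathcal Z_n(M;\Z_2)$ be the space of $n$-dimensional mod $2$ flat boundaries in $M$, and let $\bar\lambda$ generate its first cohomology group with $\Z_2$ coefficients. A {\em $p$-sweepout} is a map $\Phi:X\to\mathcal Z_n(M;\Z_2)$ from a finite cubical complex that is continuous in the flat topology, has no concentration of mass, and satisfies $\Phi^*\bar\lambda^p\neq0$. As in \cite{marques-neves,lmn},
$$\omega_p(M)=\inf_\Phi\,\sup_{x\in X}{\bf M}(\Phi(x)),$$
where ${\bf M}$ is the mass and $\Phi$ ranges over all $p$-sweepouts.

\subsection{Phase transitions}
Let $\mathcal F_p$ be the collection of compact sets $A\subset W^{1,2}(M)\setminus\{0\}$ with $A=-A$ for which the class of the double cover $A\to A/\Z_2$ has nonzero $p$-th cup power. Since $H^p(\RP^{p-1};\Z_2)=0$, we have the Borsuk--Ulam property:
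\begin{equation}\label{borsuk}
\mbox{if }A\in\mathcal F_p,\mbox{ then every odd continuous map }A\to\R^p\mbox{ has a zero.}
\end{equation}

A {\em double well potential} is a smooth, even, bounded function $W\geq0$ whose only critical points are a nondegenerate local maximum at $0$ and nondegenerate minima at $\pm1$, where $W(\pm1)=0$. Following \cite{gaspar-guaraco}, set
$$c_\varepsilon(p)=\inf_{A\in\mathcal F_p}\,\sup_{v\in A}\int_M\frac{\varepsilon|\nabla v|^2}2+\frac{W(v)}\varepsilon.$$
The next result is due to Dey \cite{dey}. We use only the upper bound for the limit.

\subsection{Theorem}\label{dey}
{\em For every double well potential and every $p\in\N$,
$$\lim_{\varepsilon\to0}c_\varepsilon(p)=\omega_p(M)\int_{-1}^1\sqrt{2W(s)}\,ds.$$}

\subsection{The model}
Set $T=-w'/w$, so that
\begin{equation}\label{riccati}
T'=n\kappa+\frac{T^2}n.
\end{equation}
For $\mu>\lambda_*$, let $\varphi$ be the first eigenfunction of \eqref{ode}, normalized by $\varphi(D)=1$ and extended to $[-D,D]$ as an odd function. Then
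$$\varphi''=T\varphi'-\mu\varphi,\qquad w(t)\varphi'(t)=\mu\int_t^Dw\varphi.$$
Hence $\varphi'>0$ on $(-D,D)$, and $\varphi:[-D,D]\to[-1,1]$ is a homeomorphism. Define
$$\theta=\theta(\mu)=\frac1{m(\mu)}\int_{-D}^Dw\varphi^2.$$
The following lemma is proved in Appendix \ref{proofA}.

\subsection{Lemma}\label{model}
{\em The functions $D$ and $m$ are well defined and smooth on $(\lambda_*,\infty)$, and
$$m'(\mu)=-\frac{\theta(\mu)}\mu\,m(\mu),\qquad\lim_{\mu\to\infty}\sqrt\mu\,m(\mu)=\pi.$$
If $\kappa>0$, then $D(\mu)\to\pi/(2\sqrt\kappa)$ as $\mu\to\lambda_*$.}

\subsection{The energies}
Let $\K=\{u\in W^{1,2}(M):|u|\leq1\}$, endowed with the $L^2$ topology. For $\mu>\lambda_*$ and $u\in\K$, set
$$E_\mu(u)=\int_M\frac{|\nabla u|^2}\mu+1-u^2,\qquad e_\mu(u)=\frac{E_\mu(u)}{m(\mu)},$$
and
$$Z_\mu(u)=\int_M|\nabla u|^2-\mu\,\theta(\mu)E_\mu(u).$$
Lemma \ref{model} gives
\begin{equation}\label{derivative}
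\frac\partial{\partial\mu}e_\mu(u)=-\frac{Z_\mu(u)}{\mu^2m(\mu)}.
\end{equation}

A {\em $p$-family} is an odd continuous map $\Phi:A\to\K$ with $A\in\mathcal F_p$. Composing a $p$-family with an odd continuous map $\K\to\K$ gives another $p$-family. The next two lemmas relate $p$-families to the two spectra.

\subsection{Lemma}\label{upper}
{\em Given $\delta>0$, for all sufficiently large $\mu$ there is a $p$-family on which $e_\mu\leq\omega_p(M)+\delta$.}

\begin{proof}
Fix $\sigma>1$. Choose a smooth nondecreasing function $\rho:[0,1]\to[0,1]$ with $\rho(0)=0$, $\rho'(0)>0$, and $\rho=1$ on $[1-\sigma^{-2},1]$. Let $W$ be a double well potential with $2W(s)=(1-s^2)\rho(1-s^2)$ on $[-1,1]$. Then
$$\max\{1-\sigma^2s^2,0\}\leq2W(s)\ \mbox{ for all }s\in\R,\qquad\int_{-1}^1\sqrt{2W}\leq\frac\pi2.$$
For $v\in W^{1,2}(M)$, let $\Phi(v)\in\K$ be the truncation of $\sigma v$ at $\pm1$. The map $\Phi$ is odd and continuous. With $\varepsilon=\mu^{-1/2}$,
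$$e_\mu(\Phi(v))\leq\frac{2\sigma^2}{\sqrt\mu\,m(\mu)}\int_M\frac{\varepsilon|\nabla v|^2}2+\frac{W(v)}\varepsilon.$$
Restrict $\Phi$ to a set $A\in\mathcal F_p$ on which the integral is at most $c_\varepsilon(p)+\varepsilon$. By Theorem \ref{dey} and Lemma \ref{model}, the upper limit as $\mu\to\infty$ of the resulting bound is at most $\sigma^2\omega_p(M)$. It suffices to take $\sigma$ close to $1$.
\end{proof}

\subsection{Lemma}\label{lower}
{\em If $\mu\geq\lambda_p$ and $\mu>\lambda_*$, then every $p$-family contains a function $u$ with
$$e_\mu(u)\geq\frac{\lambda_p}\mu\cdot\frac{\vol(M)}{m(\mu)}.$$}

\begin{proof}
By \eqref{borsuk}, some $u$ in the family is orthogonal to a set of orthonormal eigenfunctions for $\lambda_0,\ldots,\lambda_{p-1}$. Then $\int_M|\nabla u|^2\geq\lambda_p\|u\|^2$. Since $\|u\|^2\leq\vol(M)$,
$$E_\mu(u)\geq\vol(M)-\Big(1-\frac{\lambda_p}\mu\Big)\|u\|^2\geq\frac{\lambda_p}\mu\vol(M).$$
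\end{proof}

\section{Stationary functions}\label{stationary}

Fix $\mu>\lambda_*$. We say that $u\in\K$ is {\em $\mu$-stationary} if
\begin{equation}\label{variational}
\int_M\langle\nabla u,\nabla(v-u)\rangle\geq\mu\int_Mu(v-u)\quad\mbox{for all }v\in\K.
\end{equation}
In this section $u$ is $\mu$-stationary and $\Omega=\{|u|<1\}$. Our goal is to prove $Z_\mu(u)\leq0$. We start with the standard regularity for obstacle problems, whose short proof is in Appendix \ref{proofB}.

\subsection{Lemma}\label{regularity}
{\em The function $u$ lies in $W^{2,q}(M)$ for all $q<\infty$, and hence in $C^1(M)$. It is smooth in $\Omega$, its gradient vanishes on $M\setminus\Omega$, and
\begin{equation}\label{equation}
-\Delta u=\mu u\,{\bf 1}_\Omega\quad\mbox{almost everywhere.}
\end{equation}}

\subsection{Gradient Estimate}\label{gradient}
{\em The function $\varphi^{-1}(u)$ satisfies $|\nabla\varphi^{-1}(u)|\leq1$ in $\Omega$.}

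\begin{proof}
For $\sigma>1$, set $r_\sigma=\varphi^{-1}(u/\sigma)$. This is a $C^1$ function on $M$ with values in a compact subset of $(-D,D)$. The number $\max_M|\nabla r_\sigma|$ depends continuously on $\sigma$ and tends to zero as $\sigma\to\infty$. We show that it never equals $1$. It is then always less than $1$, and the estimate follows by letting $\sigma\to1$.

Suppose it equals $1$ for some $\sigma$, and write $r=r_\sigma$ and $P=|\nabla r|^2$. The set $\{P=1\}$ is closed, nonempty, and contained in $\Omega$. In $\Omega$ the function $u/\sigma=\varphi(r)$ solves $-\Delta\varphi(r)=\mu\varphi(r)$. Using $\varphi''=T\varphi'-\mu\varphi$ we obtain
\begin{equation}\label{laplacian.r}
\Delta r=-T(r)P+\mu\frac{\varphi(r)}{\varphi'(r)}(P-1).
\end{equation}

We work in a small neighborhood of a point where $P=1$, and denote by $O$ any term bounded in absolute value by a constant times $|\nabla P|+(1-P)$. We have $\nabla^2r(\nabla r,\nabla r)=\frac12\langle\nabla P,\nabla r\rangle=O$. So by \eqref{laplacian.r} the trace of $\nabla^2r$ on the $n$-dimensional space orthogonal to $\nabla r$ is $-T(r)+O$, and therefore
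$$|\nabla^2r|^2\geq\frac{T(r)^2}n+O.$$
Differentiating \eqref{laplacian.r} gives $\langle\nabla r,\nabla\Delta r\rangle=-T'(r)+O$. Moreover $\Ric(\nabla r,\nabla r)\geq n\kappa+O$. Bochner's formula and \eqref{riccati} now imply
$$\frac12\Delta P\geq\frac{T(r)^2}n-T'(r)+n\kappa+O=O.$$
Thus the nonnegative function $Q=1-P$ satisfies $\Delta Q\leq C|\nabla Q|+CQ$ near each of its zeros. By the strong maximum principle $\{P=1\}$ is open, so it is all of $M$. This is impossible, because $P=0$ at a maximum point of $u$.
\end{proof}

\subsection{Proposition}\label{integral}
{\em We have $E_\mu(u)=\vol(\Omega)$ and $Z_\mu(u)\leq0$. If $Z_\mu(u)=0$, then $|\nabla\varphi^{-1}(u)|=1$ in $\Omega$.}

\begin{proof}
Multiplying \eqref{equation} by $u$ gives $\int_M|\nabla u|^2=\mu\int_\Omega u^2$. Hence
\begin{equation}\label{Z.formula}
E_\mu(u)=\vol(\Omega),\qquad Z_\mu(u)=\mu\int_\Omega(u^2-\theta).
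\end{equation}

We now construct the test function. On $(-D,D)$ define
$$\psi(t)=\frac1{w(t)\varphi'(t)}\int_0^tw(\varphi^2-\theta),\qquad G=\varphi'\psi'.$$
The function $\psi$ is odd and $G$ is even. Differentiating $w\varphi'\psi$ and using \eqref{ode}, we find
\begin{equation}\label{G}
G=\mu\varphi\psi+\varphi^2-\theta.
\end{equation}

We claim that $G<0$ on $(-D,D)$ and that $G/(\varphi')^2$ is bounded. First, $G(0)=-\theta<0$. For $0<t<D$ consider
$$F(t)=\frac{w\varphi'G}{\mu\varphi}=\int_0^tw(\varphi^2-\theta)+\frac{w\varphi'}\mu\Big(\varphi-\frac\theta\varphi\Big).$$
The last expression is smooth up to $t=D$. It vanishes there, by the definition of $\theta$ and because $\varphi'(D)=0$. Using \eqref{ode} again,
$$F'=\frac{w(\varphi')^2}\mu\Big(1+\frac\theta{\varphi^2}\Big)>0\quad\mbox{on }(0,D).$$
So $F<0$, and hence $G<0$. Since $\varphi''(D)=-\mu$, the function $\varphi'$ has a simple zero at $D$. Thus $F$ vanishes to third order at $D$, and $G$ vanishes to second order. This proves the claim.

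The function $\Psi=\psi\circ\varphi^{-1}$ satisfies $\Psi'\circ\varphi=G/(\varphi')^2$, so it extends to a Lipschitz function on $[-1,1]$. Write $r=\varphi^{-1}(u)$ in $\Omega$ and multiply \eqref{equation} by $\Psi(u)$. Since $G<0$ and $|\nabla r|\leq1$, we obtain
$$\mu\int_\Omega u\Psi(u)=\int_\Omega\Psi'(u)|\nabla u|^2=\int_\Omega G(r)|\nabla r|^2\geq\int_\Omega G(r).$$
By \eqref{G}, the last integral equals $\mu\int_\Omega u\Psi(u)+\int_\Omega(u^2-\theta)$. Therefore $\int_\Omega(u^2-\theta)\leq0$, with equality only if $|\nabla r|=1$ in $\Omega$. The proposition follows from \eqref{Z.formula}.
\end{proof}

\section{Monotonicity}\label{monotonicity.section}

We use one step of the minimizing movement scheme for $E_\mu$. For $u\in\K$, let $S_\mu u$ be the minimizer of
$$v\mapsto E_\mu(v)+2\|v-u\|^2,\qquad v\in\K.$$
Up to a term independent of $v$, this functional is $\mu^{-1}\int_M|\nabla v|^2+\|v-2u\|^2$, which is coercive and strictly convex. So the minimizer exists, is unique, and is characterized by
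\begin{equation}\label{step.inequality}
\frac1\mu\int_M\langle\nabla S_\mu u,\nabla(v-S_\mu u)\rangle\geq\int_M(2u-S_\mu u)(v-S_\mu u)\quad\mbox{for all }v\in\K.
\end{equation}
It follows that $S_\mu$ is odd, that $\|S_\mu u-S_\mu u'\|\leq2\|u-u'\|$, and that the fixed points of $S_\mu$ are exactly the $\mu$-stationary functions. Comparing with the competitors $u$ and $0$ gives
\begin{equation}\label{descent}
E_\mu(S_\mu u)\leq E_\mu(u)-2\|S_\mu u-u\|^2,\qquad E_\mu(S_\mu u)\leq3\,\vol(M).
\end{equation}
In particular, the image of $S_\mu$ is bounded in $W^{1,2}(M)$, locally uniformly in $\mu$.

\subsection{Lemma}\label{compactness}
{\em Suppose that $\mu_i\to\mu>\lambda_*$, that $u_i\in\K$, and that $\|S_{\mu_i}u_i-u_i\|\to0$. Then a subsequence of $S_{\mu_i}u_i$ converges strongly in $W^{1,2}(M)$ to a $\mu$-stationary function.}

\begin{proof}
Along a subsequence, $v_i=S_{\mu_i}u_i$ converges to some $u\in\K$ weakly in $W^{1,2}$ and strongly in $L^2$. Then $u_i\to u$ in $L^2$ as well. Taking $v=u$ in \eqref{step.inequality} gives
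$$\limsup_{i\to\infty}\int_M|\nabla v_i|^2\leq\int_M|\nabla u|^2,$$
so the convergence is strong in $W^{1,2}$. Passing to the limit in \eqref{step.inequality} gives \eqref{variational}.
\end{proof}

The second part of the next theorem is needed only for the case of equality.

\subsection{Monotonicity Theorem}\label{monotonicity}
{\em Let $\lambda_*<a<b$ and $\delta>0$.
\begin{itemize}
\item[(1)] There is an odd continuous map $\Theta:\K\to\K$ such that
$$e_a(\Theta u)\leq e_b(u)+\delta\quad\mbox{for all }u\in\K.$$
\item[(2)] Let $L\in\R$ and $\eta>0$. Suppose that $Z_\mu(v)<-\eta$ whenever $\mu\in[a,b]$ and $v$ is $\mu$-stationary with $e_\mu(v)\geq L$. Then $\Theta$ can be chosen so that, for all $u\in\K$,
$$e_a(\Theta u)\leq\max\left\{L,\ e_b(u)-\eta\int_a^b\frac{d\mu}{\mu^2m(\mu)}\right\}+\delta.$$
\end{itemize}}

\begin{proof}
Fix $\gamma>0$ with $\gamma\int_a^b(\mu^2m(\mu))^{-1}d\mu<\delta/4$. We claim that there is a constant $C$ such that
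\begin{equation}\label{almost}
Z_\mu(S_\mu u)\leq\gamma+C\|S_\mu u-u\|^2\quad\mbox{for all }\mu\in[a,b],\ u\in\K.
\end{equation}
Otherwise, for each $i\in\N$ the inequality fails with $C=i$ for some $\mu_i$ and $u_i$. The left side is bounded by \eqref{descent}, so $\|S_{\mu_i}u_i-u_i\|\to0$. Lemma \ref{compactness} then produces $\mu\in[a,b]$ and a $\mu$-stationary function $v$ with $Z_\mu(v)\geq\gamma$. This contradicts Proposition \ref{integral}.

Under the hypothesis of (2), the same argument allows us to enlarge $C$ so that also
\begin{equation}\label{almost.strict}
Z_\mu(S_\mu u)\leq-\eta+C\|S_\mu u-u\|^2\quad\mbox{whenever }e_\mu(S_\mu u)\geq L.
\end{equation}

Take $J\in\N$ so large that $\tau=(b-a)/J$ satisfies $C\tau\leq2a^2$. Set $\mu_j=b-j\tau$ and
$$\Theta=S_{\mu_{J-1}}\circ\cdots\circ S_{\mu_0}.$$
This map is odd and continuous. Given $u\in\K$, write
$$u_0=u,\qquad u_{j+1}=S_{\mu_j}u_j,\qquad h_j=e_{\mu_j}(u_j).$$
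Thus $h_0=e_b(u)$ and $h_J=e_a(\Theta u)$.

By \eqref{descent}, the first two derivatives of $\mu\mapsto e_\mu(u_{j+1})$ are bounded on $[a,b]$ by a constant $C'$ that does not depend on $u$, $j$, or $J$. From Taylor's formula, \eqref{derivative}, and \eqref{descent} we get
\begin{align*}
h_{j+1}&\leq e_{\mu_j}(u_{j+1})+\frac{\tau Z_{\mu_j}(u_{j+1})}{\mu_j^2m(\mu_j)}+C'\tau^2\\
&\leq h_j+\frac{\tau Z_{\mu_j}(u_{j+1})-2\mu_j^2\|u_{j+1}-u_j\|^2}{\mu_j^2m(\mu_j)}+C'\tau^2.
\end{align*}
Because $C\tau\leq2\mu_j^2$, inequality \eqref{almost} gives
\begin{equation}\label{increment}
h_{j+1}\leq h_j+\frac{\tau\gamma}{\mu_j^2m(\mu_j)}+C'\tau^2.
\end{equation}
For $J$ large, the error terms in \eqref{increment} add up to at most $\delta/2$. This proves (1).

For (2), suppose first that $e_{\mu_j}(u_{j+1})<L$ for some $j$. Then $h_{j+1}\leq L+C'\tau$, and \eqref{increment} gives $h_J\leq L+\delta$ for $J$ large. Otherwise \eqref{almost.strict} applies at every step, so \eqref{increment} holds with $-\eta$ in place of $\gamma$. Summing over $j$ gives the second bound for $J$ large. In both cases the required size of $J$ does not depend on $u$.
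\end{proof}

\section{Comparison of the two spectra}\label{proofs}

\subsection{Proof of Theorem \ref{main2}}
Fix $\mu>\lambda_p$ and $\delta>0$. By Lemma \ref{upper}, there are $b>\mu$ and a $p$-family on which $e_b\leq\omega_p(M)+\delta$. Composing it with the map of Theorem \ref{monotonicity} (1) for the interval $[\mu,b]$, we obtain a $p$-family on which $e_\mu\leq\omega_p(M)+2\delta$. Lemma \ref{lower} then implies
$$\frac{\lambda_p}\mu\cdot\frac{\vol(M)}{m(\mu)}\leq\omega_p(M)+2\delta.$$
We let $\delta\to0$ and $\mu\to\lambda_p$.\qed

\subsection{Proof of Theorem \ref{main1}}
For $\kappa=0$ we have $\varphi(t)=\sin(\sqrt\mu\,t)$ and $m(\mu)=\pi/\sqrt\mu$, so the inequality is a case of Theorem \ref{main2}. Assume now that equality holds, and write $\lambda=\lambda_p$ and $\omega=\omega_p(M)=\vol(M)/m(\lambda)$.
\medskip

\noindent{\bf Claim:} {\em There is a $\lambda$-stationary function $u$ with $e_\lambda(u)\geq\omega$ and $Z_\lambda(u)=0$.}
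\medskip

Suppose not. By Proposition \ref{integral}, and by Lemma \ref{compactness} applied to sequences of stationary functions, there is $\eta>0$ such that $Z_\mu(v)<-\eta$ whenever $\mu\in[\lambda,\lambda+\eta]$ and $v$ is $\mu$-stationary with $e_\mu(v)\geq\omega-\eta$.

Given $\delta>0$, we find as in the previous proof a $p$-family on which $e_{\lambda+\eta}\leq\omega+2\delta$. Theorem \ref{monotonicity} (2), with $L=\omega-\eta$, turns it into a $p$-family on which
$$e_\lambda\leq\max\left\{\omega-\eta,\ \omega+2\delta-\eta\int_\lambda^{\lambda+\eta}\frac{d\mu}{\mu^2m(\mu)}\right\}+\delta.$$
For small $\delta$ the right side is less than $\omega$. This contradicts Lemma \ref{lower} and proves the claim.
\medskip

Let $u$ be given by the claim. By Proposition \ref{integral},
$$\vol(\Omega)=E_\lambda(u)\geq\vol(M).$$
So $\Omega$ has full measure, and in particular it is dense. Equation \eqref{equation} now says that $-\Delta u=\lambda u$ on $M$, so $u$ is smooth. The equality case of Proposition \ref{integral} gives
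\begin{equation}\label{eikonal}
|\nabla u|^2=\lambda(1-u^2)\quad\mbox{on }M.
\end{equation}
Applying Bochner's formula to \eqref{eikonal}, we obtain
$$|\nabla^2u|^2+\Ric(\nabla u,\nabla u)=\lambda^2u^2.$$

In $\Omega$, set $\nu=\nabla u/|\nabla u|$. Differentiating \eqref{eikonal} shows that $\nu$ is an eigenvector of $\nabla^2u$ with eigenvalue $-\lambda u$. Since $\Ric\geq0$, all other eigenvalues vanish. Hence $\nabla^2u=-\lambda u\,\nu\otimes\nu$ and $\nabla\nu=0$ in $\Omega$. The smooth tensor
$$\Pi=\frac1\lambda\left(du\otimes du-u\nabla^2u\right)$$
equals $\nu\otimes\nu$ in $\Omega$. By density, it is a parallel orthogonal projection of rank one on all of $M$. Its image is a parallel line field, and the universal cover splits by de Rham's theorem.\qed

\subsection{Proof of Corollary \ref{products}}
Let $M=N\times S^1_\ell$. By hypothesis, every eigenfunction of $M$ with eigenvalue less than $(2\pi j/\ell)^2$ is constant along $N$. Hence
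$$\lambda_{2j-1}(M)=\lambda_{2j}(M)=(2\pi j/\ell)^2,$$
and for these two indices the lower bound in Theorem \ref{main1} equals $2j\,\vol(N)$.

For the upper bound, consider the $(2j+1)$-dimensional space of trigonometric polynomials $f$ of degree at most $j$ on $S^1_\ell$. The map
$$[f]\mapsto\partial\big(N\times\{f<0\}\big)$$
is defined on $\RP^{2j}$, is continuous in the flat topology, and has no concentration of mass. Along a path from $f$ to $-f$ the region is exchanged with its complement, so the map pulls $\bar\lambda$ back to the generator of $H^1(\RP^{2j};\Z_2)$. It is therefore a $2j$-sweepout. A nonzero $f$ has at most $2j$ zeros, so
$$\omega_{2j-1}(M)\leq\omega_{2j}(M)\leq2j\,\vol(N).$$
This completes the proof.\qed

\subsection{Proof of Corollary \ref{sphere}}
Take $\kappa=1$. By Lemma \ref{model}, the function $1/m$ is continuous and strictly increasing on $[n+1,\infty)$, and $1/m(n+1)=\vol(S^n)/\vol(S^{n+1})$. So Theorem \ref{main2} makes $\lambda_{n+1}(M)$ as close to $n+1$ as we wish, once $\varepsilon(n)$ is small.

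We conclude with a theorem of Aubry \cite{aubry}: for each $d$ there is $\varepsilon'(d)>0$ such that a closed $d$-manifold with $\Ric\geq d-1$ and $\lambda_d\leq d+\varepsilon'(d)$ is diffeomorphic to $S^d$.\qed

\appendix

\section{}\label{proofA}

\begin{proof}[Proof of Lemma \ref{model}]
For $D>0$, with $D<\pi/(2\sqrt\kappa)$ if $\kappa>0$, let $\mu(D)$ be the least eigenvalue of \eqref{ode}. It is simple, so it depends smoothly on $D$.

Let $y(t,\mu)$ solve $-(wy')'=\mu wy$ with $y(0)=0$ and $y'(0)=1$, and let a dot denote the derivative in $\mu$. Then $\big(w(y'\dot y-y\dot y')\big)'=wy^2$. At $\mu=\mu(D)$ we have $y'(D)=0$, so
$$-w(D)y(D)\dot y'(D)=\int_0^Dwy^2,\qquad y''(D)=-\mu y(D).$$
Differentiating the identity $y'(D,\mu(D))=0$ now gives
\begin{equation}\label{hadamard}
\frac{d\mu}{dD}=-\frac{\mu\,w(D)}{\int_0^Dw\varphi^2}<0,\qquad\mbox{where }\varphi=y/y(D).
\end{equation}

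We next determine the range of $\mu(D)$. Since $w(0)=1$, the Rayleigh quotient shows that $D^2\mu(D)\to\pi^2/4$ as $D\to0$. If $\kappa\leq0$, the test function $\min\{t,1\}$ shows that $\mu(D)\to0$ as $D\to\infty$. If $\kappa>0$, the function $s(t)=\sin(\sqrt\kappa\,t)$ solves $-(ws')'=\lambda_*ws$, and integration by parts gives
$$(\mu(D)-\lambda_*)\int_0^Dw\varphi s=w(D)s'(D)>0.$$
Hence $\mu(D)>\lambda_*$. Using $s$ as a test function shows that $\mu(D)\to\lambda_*$ as $D\to\pi/(2\sqrt\kappa)$.

In every case $D\mapsto\mu(D)$ is a decreasing diffeomorphism onto $(\lambda_*,\infty)$. The two limits in the lemma follow. Finally, by \eqref{hadamard},
$$m'(\mu)=2w(D)D'(\mu)=-\frac2\mu\int_0^Dw\varphi^2=-\frac{\theta(\mu)}\mu\,m(\mu).$$
\end{proof}

\section{}\label{proofB}

\begin{proof}[Proof of Lemma \ref{regularity}]
Let $\zeta\geq0$ be a smooth function on $M$, and set $\beta(s)=\min\{1,(1-s)/\varepsilon\}$ for $s\in[-1,1]$. For small $t>0$, the function $u+t\zeta\beta(u)$ lies in $\K$. Inserting it in \eqref{variational} and using $\beta'\leq0$, we get
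$$\int_M\beta(u)\langle\nabla u,\nabla\zeta\rangle\geq\mu\int_Mu\zeta\beta(u)\geq-\mu\int_M\zeta.$$
Since $\nabla u=0$ almost everywhere on $\{u=1\}$, letting $\varepsilon\to0$ gives $\Delta u\leq\mu$ in the sense of distributions. The function $-u$ is also stationary, so $|\Delta u|\leq\mu$. Elliptic regularity implies $u\in W^{2,q}(M)$ for all $q<\infty$.

Every point of $M\setminus\Omega$ is an extremum of $u$, so $\nabla u=0$ there. It follows that $\Delta u=0$ almost everywhere on $M\setminus\Omega$. In the open set $\Omega$, compactly supported variations of both signs are allowed in \eqref{variational}. Hence $-\Delta u=\mu u$ in $\Omega$, and $u$ is smooth there.
\end{proof}

\end{document}
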